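\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CS}{\mathcal S}
\newcommand{\CU}{\mathcal U}
\newcommand{\CV}{\mathcal V}
\newcommand{\CW}{\mathcal W}
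\newcommand{\sH}{\mathsf H}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\mult}{\operatorname{mult}}

\begin{document}

\title[Rank rigidity for automorphism groups]{Rank rigidity for automorphism groups of projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a group of automorphisms of a complex projective manifold $X$, no finite-index subgroup of which preserves a non-trivial fibration or a ray of movable divisor classes. We prove that if $G$ contains a commutative subgroup of dynamical rank two, then $X$ is equivariantly birational to a finite quotient of an abelian variety. For all other such groups, the bound $\dim X-1$ of Dinh and Sibony therefore drops to $1$. Nothing is assumed about the dimension or the canonical class, and the commutative subgroup may preserve fibrations. The main tool is a theorem of the cube for nef classes.
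\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective manifold of dimension $n$, and $N^1(X)$ its real N\'eron--Severi space. By the theorems of Gromov and Yomdin, an automorphism has positive entropy exactly when its spectral radius on $N^1(X)$ exceeds $1$. The {\it dynamical rank} of a commutative group of automorphisms is the rank of its quotient by the subgroup of elements of zero entropy.

The basic examples of higher rank come from abelian varieties. For $G\le\Aut(X)$, we say that $(X,G)$ is {\it Kummer} if $X$ is birational to the quotient of an abelian variety by a finite group, in such a way that every element of $G$ lifts to an affine automorphism. The following is known.

\begin{theorem}[\cite{DS,Z2,DHZ}]\label{known}
A commutative group $\Gamma\le\Aut(X)$ has dynamical rank at most $n-1$. If equality holds, $n\ge3$ and $X$ is not rationally connected, then a finite-index subgroup of $\Gamma$ is Kummer.
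\end{theorem}

Both assertions extend to solvable groups \cite{Z1,DHZ}. See \cite{Zho} for K\"ahler threefolds and \cite{HL} for rank $n-2$. Cantat and Zeghib \cite{CZ} classified the holomorphic actions of lattices in simple groups of rank $n-1\ge2$. In all these results the rank is close to the dimension. Recently Rodriguez Hertz and Wang \cite{RW} classified, in any dimension, the real-analytic actions of higher rank lattices which preserve an ergodic volume. Their proof rests on cocycle superrigidity.

Dinh, Hu and Zhang \cite[Problem 1.7]{DHZ} asked, for solvable groups, what happens in any rank $\ge2$ when there is no invariant fibration. We study this question for large groups, about which we make no algebraic assumption.

A {\it fibration} is a dominant rational map with irreducible general fibre, and an object is {\it periodic} if its $G$-orbit is finite. The group $G$ is {\it primitive} if there is no periodic fibration $X\dashrightarrow W$ with $0<\dim W<n$. It is {\it non-elementary} if the closed cone of movable divisors in $N^1(X)$ has no periodic ray. On a surface this is the usual notion. Here is our main result.

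\begin{theorem}\label{main}
Let $X$ be a complex projective manifold and $G\le\Aut(X)$ a primitive non-elementary group. Then $(X,G)$ is Kummer, or every commutative subgroup of $G$ has dynamical rank at most $1$.
\end{theorem}

In particular, quotients of abelian varieties can be recognized from the action on cohomology alone.

\begin{corollary}\label{cor}
Let $G\le\Aut(X)$ be a group whose finite-index subgroups all act irreducibly on $N^1(X)$. If $G$ contains a commutative subgroup of dynamical rank $2$, then $X$ has a finite \'etale cover which is an abelian variety.
\end{corollary}

\begin{remark}
Non-elementary groups on general Wehler K3 surfaces show that rank $1$ does not suffice, and their products show that primitivity is needed. Theorem \ref{main} allows $X$ to be rationally connected, and it allows groups such as $\bZ^{\oplus2}*\bZ$, which have no superrigidity. We do not treat non-projective K\"ahler manifolds or elementary groups. Solvable groups are elementary, so we do not solve \cite[Problem 1.7]{DHZ} as it is stated.
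\end{remark}

\begin{problem}
Is a primitive, non-elementary, non-Kummer group always a discrete subgroup of some $\mathrm O(1,k)$, up to finite index and finite kernel?
\end{problem}

Section \ref{s2} produces invariant fibrations from Seshadri constants. Sections \ref{s3} and \ref{s4} show that, in rank two, the tangent bundle is small in a suitable sense. Section \ref{s5} studies this situation, and Section \ref{s6} concludes.

\medskip\noindent
{\bf Idea of the proof.}
A generic nef class $L$ in the limit set of $G$ is not big, say $L^m\ne0=L^{m+1}$. Think of $L^m$ as the class of a leaf of a foliation. By primitivity the Seshadri constants of $H+tL$, with $H$ ample, tend to infinity. This forces $T_X$ to be almost flat along the leaves, up to a twist by $K_X$.

In the main case, a subgroup of rank two gives three transversal families of leaves. As in the theorem of the cube, flatness along three families implies flatness on $X$, away from periodic divisors. The foliations need not exist, so we replace their leaves by thickened complete intersections.

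We then minimize the structure group of $T_X$ over all equivariant finite covers. Suppose that none of these covers has a non-zero holomorphic $1$-form. A trivial structure group gives a flat connection which cannot exist. A non-trivial one is excluded by a determinant argument in characteristic $p$. This last argument adapts the Frobenius method on $X\times X$ used for the abundance conjecture in \cite{OA}.

\medskip\noindent
{\bf Conventions.}
Classes are pulled back without change of notation. We write $A\le B$ if $B-A$ is pseudo-effective, where $A$ may live on a higher birational model. For classes or numbers, $A\lesssim B$ means $A\le CB$ for a constant $C>0$. If a group of automorphisms preserves a fibration, it acts biregularly on smooth projective models of the base and of the graph, by Chow varieties and functorial resolution. We use such models freely. We write $B\equiv P_\sigma(B)+N_\sigma(B)$ for the divisorial Zariski decomposition \cite{Ny}.

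\section{Seshadri constants and invariant fibrations}\label{s2}

Let $A$ be a big $\bQ$-divisor on a projective manifold $Y$ of dimension $d$, and $y$ a very general point. Let $B_t(y)$ be the intersection of the effective $\bQ$-divisors $D\sim_\bQ A$ with $\mult_yD>t$. Following Ambro and Ito \cite{AI}, put
$$\epsilon_i(A):=\inf\{t\ge0:\operatorname{codim}_yB_t(y)<i\}.$$
Then $\epsilon_1\ge\dots\ge\epsilon_d$. The number $\epsilon_1$ is the supremum of the multiplicities at $y$, and $\epsilon_d$ is the Seshadri constant when $A$ is ample. Moreover
\begin{equation}\label{mink}
\epsilon_1\cdots\epsilon_d\le\vol(A)\le d!\,\epsilon_1\cdots\epsilon_d .
\end{equation}
We also use the differentiation lemma \cite{EKL,Na,AI}: if $S$ is a component of $B_t(y)$ through $y$, then $\mult_SD\ge\mult_yD-t$ for every effective $D\sim_\bQ A$. The next lemma goes back in essence to Nakamaye and to Hwang and Keum \cite{HK}.

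\begin{lemma}\label{gap}
Let $A$ be ample and $\epsilon_i>4\epsilon_{i+1}$, with $1\le i<d$. There is a fibration whose fibre $S$ through $y$ coincides near $y$ with $B_t(y)$ for $\epsilon_{i+1}\le t\le\epsilon_i/2$. It satisfies $A^{d-i}\cdot S\le2^dd!\,\epsilon_{i+1}^{d-i}$.
\end{lemma}

\begin{proof}
Let $S$ be a component of codimension $i$ of $B_{\epsilon_{i+1}}(y)$ through $y$. A very general point $y'$ of $S$ is very general in $Y$. The differentiation lemma gives $B_t(y')\subset B_{t+\epsilon_{i+1}}(y)$. For $t$ in the given range, $S$ is a component of the second set, and the first has codimension $i$ at $y'$. So $B_t(y')=S$ near $y'$. Thus $S$ is determined by any of its very general points, and the $S$ are the fibres of a fibration.

Choose successively effective $D_1,\dots,D_i\sim_\bQ A$ which meet properly at $y$, with $\mult_yD_j>3\epsilon_j/4$. Then $\mult_SD_j\ge\epsilon_j/2$. Hence $A^d\ge2^{-i}\epsilon_1\cdots\epsilon_i\,A^{d-i}\cdot S$, and we apply \eqref{mink}.
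\end{proof}

The {\it nef reduction} of a nef class $L$ \cite{BCE} is the fibration which contracts a curve $C$ through a very general point exactly when $L\cdot C=0$. It is constant only if $L=0$.

\begin{corollary}\label{sesh}
If the nef reduction of $L$ is birational and $H$ is ample, then the Seshadri constant of $H+tL$ at a very general point tends to infinity with $t$.
\end{corollary}

\begin{proof}
Replace $H+tL$ by a nearby rational class. Its volume tends to infinity. If $\epsilon_d$ stays bounded, then along a subsequence some $\epsilon_i$ tends to infinity while $\epsilon_{i+1}$ is bounded. Lemma \ref{gap} gives fibres $S_t$ with $(H+tL)^{d-i}\cdot S_t$ bounded. They have finitely many numerical classes. So $L\cdot H^{d-i-1}\cdot S_t=0$ for large $t$, a contradiction.
\end{proof}

Let $G$ be a finitely generated group of birational maps of $Y$. A sequence $(B_j)$ of big $\bQ$-divisors is {\it quasi-invariant} if for each $g\in G$ we have $g^*B_j\lesssim B_j$, uniformly in $j$.

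\begin{corollary}\label{round}
Let $(B_j)$ be quasi-invariant. Choose ample $\bQ$-divisors $A_j\le B_j$ on higher models, with $B_j-A_j$ effective and $A_j^d\ge\vol(B_j)/2$. Along a subsequence, one of the following holds, with constants independent of $j$.
\begin{itemize}
\item[(1)] $\epsilon_1(B_j)\lesssim\vol(B_j)^{1/d}\lesssim\epsilon_d(A_j)$.
\item[(2)] There are $G$-invariant fibrations, with very general fibres $S_j$ of dimension $0<s<d$, such that $N^s\cdot S_j\lesssim\epsilon_d(A_j)^s$ for every nef $N\le B_j$.
\end{itemize}
\end{corollary}

\begin{proof}
If $N\le B_j$ is nef, then $(A_j+N)^d\le2^{d+1}A_j^d$, so $N\lesssim A_j$ by Siu's inequality. Hence $\epsilon_1(B_j)\lesssim\epsilon_1(A_j)$ and $(A_j)$ is quasi-invariant. If $\epsilon_1(A_j)/\epsilon_d(A_j)$ is bounded, we get (1) from \eqref{mink}.

Otherwise, pass to a subsequence and apply Lemma \ref{gap} to the largest $i$ with $\epsilon_i/\epsilon_{i+1}\to\infty$. This gives the inequality in (2). For a generator $g$, choose $C$ such that $Cg^*A_j-A_j$ is big for all $j$. Near $y$, the set $B_t(y)$ for $g^*A_j$ is contained in the set $B_{Ct}(y)$ for $A_j$. Taking $t=\epsilon_{i+1}$ shows that $g$ preserves the fibration when $j$ is large.
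\end{proof}

\section{Limit classes and the cotangent bundle}\label{s3}

In Sections \ref{s3} and \ref{s4}, the group $G\le\Aut(X)$ is primitive and non-elementary. Passing to a finite-index subgroup, we assume that its Zariski closure in $\GL(N^1(X))$ is connected. Fix a very ample divisor $H$ with $T_X(H)$ globally generated, and write $K=K_X$.

We regard a product of $j$ classes as a multilinear form in $n-j$ further classes; it is zero if $j>n$. Let $\Gamma$ be $\bZ$ or $\bZ^{\oplus2}$. A representation of $\Gamma$ is the direct sum of its {\it weight spaces}, indexed by homomorphisms $\chi:\Gamma\to\bR$. On the space of weight $\chi$, all eigenvalues of $\gamma\in\Gamma$ have modulus $e^{\chi(\gamma)}$. The next lemma is a form of \cite[Lemme 4.4]{DS}.

\begin{lemma}\label{indep}
Let $L_1,\dots,L_s$ be nef classes of distinct weights for $\Gamma\le\Aut(X)$. If $L_i^{m_i}\ne0$ for all $i$, then $L_1^{m_1}\cdots L_s^{m_s}\ne0$.
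\end{lemma}

\begin{proof}
Otherwise a minimal vanishing monomial can be written $MLL'$, where $L,L'$ have distinct weights and $ML,ML'$ are non-zero. We show that $ML$ and $ML'$ are proportional, which is absurd as their weights differ. This is clear if they have degree $n$.

If not, take ample classes $H_1,H_2,\dots$. By the Hodge index theorem, the form $(u,v)\mapsto MuvH_1H_2\cdots$ has exactly one positive eigenvalue. The classes $L,L'$ are orthogonal and lie in its closed positive cone, so they are proportional modulo its kernel. Thus the ratio of $MLH_0H_1\cdots$ to $ML'H_0H_1\cdots$ does not depend on the ample class $H_0$. By symmetry it is constant.
\end{proof}

Choose a minimal non-zero closed convex $G$-invariant subcone $\CC$ of the nef cone. Let $V$ be its span, and $V'$ the smallest rational subspace containing $V$. As $G$ is non-elementary, $\dim V\ge2$. Let $\Lambda\subset\CC\setminus\{0\}$ be the closure of the union of the extremal rays.

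\begin{lemma}\label{limit}
\begin{itemize}
\item[(1)] The action of $G$ on $\bP(\Lambda)$ is minimal. A polynomial which vanishes on a non-empty open subset of $\Lambda$ vanishes on $\Lambda$.
\item[(2)] Some element of $G$ has at least two weights on $V$.
\item[(3)] If $\Gamma\le G$ and $\chi$ is a vertex of the convex hull of the weights of $\Gamma$ on $V$, then $\Lambda$ contains a class of weight $\chi$.
\end{itemize}
\end{lemma}

\begin{proof}
The orbit of any ray of $\CC$ generates $\CC$. By Milman's theorem its closure contains $\bP(\Lambda)$, which gives minimality. Finitely many translates of a non-empty open set then cover $\bP(\Lambda)$, and the Zariski closure of $\bP(\Lambda)$ is irreducible. This proves (1).

Take $D$ in the relative interior of $\CC$, and $g_k\in G$ such that the ray of $g_k^*D$ tends to an extremal ray $\bR_+e$. A limit $\pi$ of the normalized restrictions $g_k^*|_V$ maps $\CC$ into this ray, so it has rank one. The orbit of $e$ spans $V$, so $g^*\pi$ has non-zero trace for some $g\in G$. Then $g^*g_k^*$ has a simple dominant eigenvalue for large $k$. This proves (2).

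For (3), choose $\gamma\in\Gamma$ at which $\chi$ exceeds the other weights, and $L\in\Lambda$ with a non-zero component of weight $\chi$. Take a limit of the normalized classes $(\gamma^k)^*L$.
\end{proof}

By minimality there is $m\ge1$ with $L^m\ne0=L^{m+1}$ for all $L\in\Lambda$. Fix a countable family of polynomials containing all those with rational coefficients. A tuple in $\Lambda^s$ is {\it generic} if every member of the family which vanishes at it vanishes on $\Lambda^s$. Generic tuples are dense by (1) and Baire's theorem. By (2), (3) and Lemma \ref{indep}, a generic pair satisfies
\begin{equation}\label{pair}
L_1^mL_2^m\ne0 .
\end{equation}
If $L$ is generic, a rational linear form which vanishes on $L$ vanishes on $V'$. So the nef reduction of $L$ is $G$-invariant, and it is birational by primitivity.

\begin{lemma}\label{mmp}
For each rational $\delta>0$ there are a smooth birational model $\widetilde X\to X$ and a decomposition $K+\delta H=P+N$ into $\bQ$-divisors on $\widetilde X$, with $N$ effective, such that the following holds for every generic $L$ and all large $t$.
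\begin{itemize}
\item[(1)] The class $P+tL$ is nef and big. It is the largest nef class $\le K+\delta H+tL$, and its Seshadri constant at a very general point tends to infinity with $t$.
\item[(2)] $K_{\widetilde X}\cdot(P+tL)^{n-1}\le(P+tL)^n$.
\item[(3)] If $v$ is a divisor with class in $V'$, every section of $j(K+\delta H)+v$ vanishes along $jN$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose divisors $v_l$ spanning $V'$, and $\eta>0$ such that all $\delta H\pm\eta v_l$ are ample. Suppose that $X'$ is obtained from $X$ by steps of a $(K+\delta H)$-minimal model program on which $V'$ is trivial. The $v_l$ remain Cartier and $L$ remains nef on $X'$. The classes $K+\delta H\pm\eta v_l$ remain log canonical classes of klt pairs.

Let $C$ be a curve of minimal degree in a $(K+\delta H)$-negative extremal ray of $X'$. The bound on the length of extremal rays gives $(K+\delta H)\cdot C\ge-2n$ and $|v_l\cdot C|\le2n/\eta$. So $L\cdot C$ belongs to a finite set which does not depend on $X'$. For large $t$, every $(K+\delta H+tL)$-negative extremal ray is therefore $L$-trivial, hence $V'$-trivial.

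Thus a $(K+\delta H+tL)$-program with scaling consists of $V'$-trivial steps. It terminates by \cite{BCHM}. It cannot end with a Mori fibre space, since the nef reduction of $L$ is birational. So it ends with a model $X'$ on which $K+\delta H+tL$ is nef. This model has no $V'$-trivial $(K+\delta H)$-negative ray, so it works for every generic $L$.

Let $\widetilde X$ be a common resolution and $P$ the pull-back of $K+\delta H$ from $X'$. Then $N$ is effective and exceptional over $X'$, which gives (3). The maximality in (1) follows from the negativity lemma, and (2) from the projection formula. Applying the construction to $\delta/2$ shows that $K+\frac\delta2H+t_0L\ge0$ for some $t_0$. So $\frac\delta2H+(t-t_0)L\le P+tL$, and Corollary \ref{sesh} completes the proof.
\end{proof}

\begin{definition}
A class $B$ {\it dominates} a vector bundle $\CE$ if, for every $\bQ$-divisor $B'$ with $B'-B$ ample, $\Sym^k\CE\otimes\CO(kB')$ is generically generated by its sections for all sufficiently divisible $k$.
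\end{definition}

This is Viehweg's weak positivity of $\CE$ twisted by $B$ \cite{Vi}. The condition is closed in $B$. It is preserved by increasing $B$, by dominant pull-back, by direct sums and by generically surjective maps. It is additive under tensor products.

\begin{lemma}\label{rank}
There is $\eta_n>0$ with the following property. Let $\CE$ have rank $n\ge2$ and let $k$ be large in terms of $n$. If the sections of $\Sym^k\CE\otimes\CO(kB)$ generate a subsheaf of rank at least $(1-\eta_n)\rk\Sym^k\CE$, then $c_1(\CE)+(n+1)B$ dominates $\CE$.
\end{lemma}

\begin{proof}
Vanishing to order $k/(2n+2)$ at a point imposes on forms of degree $k$ on $\bP^{n-1}$ a proportion of conditions which is bounded below in terms of $n$. So, for small $\eta_n$, our linear system has multiplicity less than $k/(2n+2)$ at each point of the general fibre of $\bP(\CE)$. If $D$ is a general member, the boundary $\frac{n+1}kD$ is klt on this fibre. Its relative log canonical divisor is $\CO(1)+c_1(\CE)+(n+1)B$. Direct images of multiples of such a divisor are weakly positive \cite[Theorem 4.13]{Ca}.
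\end{proof}

We will use Langer's bound \cite{La}, which holds in any characteristic. Let $A$ be an ample $\bQ$-divisor on a projective manifold of dimension $d$. A torsion-free sheaf $\CE$ of rank $r$ with maximal slope at most $\mu A^d$, where $\mu\ge0$, satisfies
\begin{equation}\label{langer}
h^0(\CE)\le r\,\frac{A^d}{d!}\,\bigl(\mu+C\log(r+1)\bigr)^d .
\end{equation}
Here $C$ depends only on $d$ and on a very ample multiple of $A$.

\begin{proposition}\label{siegel}
There is an integer $C_0$, depending only on $n$, such that for generic $L$, rational $\delta>0$ and large $t$, the class $C_0(K+\delta H)+tL$ dominates $\Omega_X$ and $T_X$.
\end{proposition}

\begin{proof}
By Lemma \ref{mmp}, there is an ample $\bQ$-divisor $A\le P+tL$ on $\widetilde X$ with $K_{\widetilde X}\cdot A^{n-1}\le2A^n$ and $\epsilon_n(A)>2n$. Let $e$ be the degree of the positive part of the Harder--Narasimhan filtration of $T_{\widetilde X}$. If $e>0$, Miyaoka's theorem \cite{SB} gives a rational curve of degree at most $2nA^n/e$ through a very general point. So $e\le A^n$, and the maximal slope of $\Omega_{\widetilde X}$ is at most $3A^n$.

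Filter the sections of $kA\boxtimes lA$ on $\widetilde X\times\widetilde X$ by their order along the diagonal. The $j$-th graded piece generates a subsheaf $\CU_j$ of $\Sym^j\Omega_{\widetilde X}\otimes\CO((k+l)A)$. For large divisible $k$, the divisor $kA$ separates $k$-jets at a general point. So the sections of order $\ge k$ have codimension at least $h^0(lA)\sum_{j<k}\rk\Sym^j\Omega_{\widetilde X}$. By \eqref{langer},
$$h^0(lA)\sum_{j<k}\rk\Sym^j\Omega_{\widetilde X}\le\frac{A^n}{n!}\,(l+4k+o(k))^n\sum_{j<k}\rk\CU_j .$$
Take for $l/k$ a large constant depending only on $n$. Then Lemma \ref{rank} applies to $\CU_j$ for some $k/2\le j<k$. So $K_{\widetilde X}+CA$ dominates $\Omega_{\widetilde X}$, where $C$ depends only on $n$. Push forward to $X$ and use $T_X=\bigwedge^{n-1}\Omega_X\otimes\CO(-K)$.
\end{proof}

\section{A theorem of the cube for nef classes}\label{s4}

From now on $G$ is finitely generated.

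\begin{definition}\label{small}
A pseudo-effective class $\Theta$ is {\it small} if
\begin{itemize}
\item[(a)] $g^*\Theta\lesssim\Theta$ for each $g\in G$;
\item[(b)] there are $g_k\in G$, of word length $\ell_k\to\infty$, such that $\log\|g_k^*\|\gtrsim\ell_k$ and $\log\|g_k^*\Theta\|\le o(\ell_k)$.
\end{itemize}
\end{definition}

By (b), a small class is not big. The goal of this section is the following result.

\begin{theorem}\label{cube}
Suppose that $G$ contains a group $\Gamma\cong\bZ^{\oplus2}$ whose non-trivial elements have positive entropy. Then a small class dominates $\Omega_X$ and $T_X$.
\end{theorem}

Let $s$ be $2$ or $3$, and let $(L_1,\dots,L_s)$ be a generic tuple with $L_1^m\cdots L_s^m\ne0$. Put
$$F:=L_1+\dots+L_s,\qquad h:=sm,\qquad c:=n-h .$$
Let $Y$ be a very general complete intersection of $c$ members of $|2H|$. Then $F|_Y$ is nef and big. Call an effective divisor $E$ on $Y$ {\it null} if $F^{h-1}\cdot E=0$.

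The null prime divisors are the divisorial components of the augmented base locus of $F|_Y$ \cite{ELMNP}. They are linearly independent in $N^1(Y)$. Indeed, if $E$ is null, the function $\vol(F|_Y+tE)^{1/h}$ of $t\ge0$ is concave and non-decreasing, with derivative $0$ at $0$. So it is constant, and $E=N_\sigma(F|_Y+E)$ by \cite{FKL}.

\begin{lemma}\label{null}
Every null prime divisor of $Y$ is cut out by a periodic divisor of $X$.
\end{lemma}

\begin{proof}
Only finitely many prime divisors $E$ of $X$ satisfy $F^{h-1}H^cE=0$, since they cut out null divisors. By genericity this condition is $G$-invariant, so these $E$ are periodic. It remains to show, for $c\ge1$, that the null divisors do not sweep out $X$ as $Y$ varies. If $h=2$, this holds because the nef reduction of $F$ is birational.

Let $h\ge3$. The universal complete intersection is a bundle over $X$ whose fibre is a product of $c$ projective spaces. A divisor in it which dominates $X$ is non-trivial on one of these factors. Fixing the other $c-1$ equations, we may assume $c=1$; the group plays no further role. Let $\Sigma$ be the union of the prime divisors $E$ with $F^{h-1}HE=0$.

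Take very general sections $s_1,s_2$ of $H$ and $\sigma$ of $2H$. Put $Y_t=\{s_1s_2+t\sigma=0\}$, $Y^i=\{s_i=0\}$ and $B=Y^1\cap Y^2$. For very general $t$, let $E_t$ be the sum of the null prime divisors of $Y_t$ not contained in $\Sigma$. Its limit at $t=0$ is $E^1+E^2$, with $E^i$ null on $Y^i$. It does not contain $B$, which is not null. The total space of the pencil is smooth along $B\setminus\{\sigma=0\}$, so the closure of the family $E_t$ is Cartier there. Since $\sigma$ is general, we get $E^1|_B=E^2|_B$.

Suppose that a component of $E^1$ is not contained in $\Sigma$. It then sweeps out $X$ as $Y^1$ varies. Let $x$ be a very general point of its intersection with $Y^2$. The pair $(x,Y^2)$ is a very general incident pair, so $x$ lies on no null divisor of $Y^2$. This contradicts $E^1|_B=E^2|_B$.

Hence $E^i=E|_{Y^i}$ for one divisor $E$ supported on $\Sigma$. So $E_t$ and $E|_{Y_t}$ have the same class in $H^4(X,\bQ)$. By the Lefschetz theorems they have the same class in $H^2(Y_t,\bQ)$. Linear independence gives $E_t=0$.
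\end{proof}

Let $u>0$ be rational. Choose $\bQ$-divisors $A_i$ with $A_i-L_i$ ample, and put $A=\sum A_i$. For large divisible $k$, let $I_i$ be the ideal of $m$ very general members of $|kuA_i|$. The sheaf $\CS$ will be either $\Sym^k\Omega_X$ or $\CO_X$. We write $r$ for its rank.

\begin{lemma}\label{lift}
Given a bounded subset of $N^1(X)$, there are an integer $T$ and a periodic effective $\bQ$-divisor $E$, independent of $u$ and the $A_i$, with the following property. Let $B$ be a $\bQ$-divisor with class in this subset, and let $a,b$ be positive integers with $(b-a)u\ge T$. For large divisible $k$, every section of $\CS(k(B+auA))$ on the subscheme defined by $I_1^b\cdots I_s^b$ extends to a rational section on $X$ with poles at most $kE$.
\end{lemma}

\begin{proof}
Blow up the base locus of $c+1$ very general sections of $2H$, to get $\varphi:X_0\to\bP^c$. All fibres have dimension $h\ge2$. Those over points of codimension at most one are integral, as one sees on a Lefschetz pencil. So vertical prime divisors are pull-backs, and they lie in no proper relative base locus.

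Take a rational class $F'$ close to $F$, with $F-F'$ ample. By Lemma \ref{null}, every divisor in the relative stable base locus of $F'$ is exceptional over $X$ or periodic. Resolve the relative base ideal. We get a smooth model $X_1$ and an effective $\bQ$-divisor $E_1$ such that $F-E_1$ is $\varphi$-ample and the push-forward of $E_1$ to $X$ is periodic. Choose $T$ so that $T(F-E_1)-B-H$ is $\varphi$-ample for all $B$ in our subset. Let $E$ be the push-forward of $TE_1$.

Powers of a complete intersection ideal with equations of equal degree have linear resolutions. So, on $X_1$, the ideal $I_1^b\cdots I_s^b$ has a resolution of length $s(m-1)\le h-2$ by sums of line bundles $\CO(-ku\sum b_iA_i)$ with $b_i\ge b$. It is enough to prove that
$$H^j\Bigl(X_1,\CS\bigl(k(B+TE_1-u\textstyle\sum(b_i-a)A_i)\bigr)\Bigr)=0\qquad\text{for }j<h .$$
Recall that $T_X(H)$ is globally generated. By the relative Kodaira--Griffiths vanishing theorem, the Serre dual of this sheaf has no higher direct image under $\varphi$. So it has no cohomology in degrees greater than $c=n-h$.
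\end{proof}

We now produce sections to which Lemma \ref{lift} applies. Fix a rational $0<\delta\le1$, and take $\widetilde X,P,N$ from Lemma \ref{mmp}. Choose $\bQ$-divisors $L_i'$ with classes in $V'$ close to $L_i$.

Suppose first that $\CS=\Sym^k\Omega_X$. Apply Proposition \ref{siegel} with $\delta/2$. For large $t$ and each $i$, we get generic bases $e^i$ of $\CS$ and $f^i$ of $\CS^\vee$, made of global sections with values in $k(C_0(K+\delta H)+tL_i')$. Let $\widetilde\CS$ be the sheaf on $\widetilde X$ of sections of $\CS(kC_0(K+\delta H))$ whose pairings with the members of all the $f^i$ vanish along $2kC_0N$. By Lemma \ref{mmp}(3), the members of $e^i$ satisfy this condition. So for every $i$ we have injections
\begin{equation}\label{sandwich}
\CO(-ktL_i')^{\oplus r}\longrightarrow\widetilde\CS\longrightarrow\CO\bigl(k(2C_0P+tL_i')\bigr)^{\oplus r}.
\end{equation}
If $\CS=\CO_X$, we put $\widetilde\CS=\CO$ and read $C_0=t=0$. The ideals $I_i$ are always chosen last, after $k$ and all the sheaves under consideration.

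Fix an integer $a>m$ and rational numbers $\lambda>0$, $\delta'\ge0$. Put
$$Q:=\lambda P+\delta'H,\qquad w:=\frac{u^h}{c!}\,L_1^m\cdots L_s^m\,Q^c,\qquad\nu(b):=\binom{b+m-1}{m}.$$
We have $w>0$, because $P+t'F$ is nef and big for large $t'$. Let $\beta=(\beta_1,\dots,\beta_s)$ consist of positive integers or $\infty$, not all infinite. With the convention $I_i^\infty=0$, define
$$\CV(\beta):=H^0\Bigl(\widetilde X,\ \widetilde\CS\bigl(k(Q+auA)\bigr)\otimes\CO/\textstyle\sum I_i^{\beta_i}\Bigr).$$
A quantity is {\it negligible} if its quotient by $rk^n$ tends to $0$ when first $k\to\infty$ and then $A_i,L_i'\to L_i$, all other parameters being fixed.

\begin{lemma}\label{count}
Let $J=\{i:\beta_i<\infty\}$ and $d=n-m|J|$. Up to negligible terms, the following holds.
\begin{itemize}
\item[(1)] $\displaystyle\dim\CV(\beta)\le\frac{rk^n}{d!}\,(Q+2C_0P+auF)^d\prod_{i\in J}\nu(\beta_i)(uL_i)^m$. For the sections lying in a given saturated subsheaf of $\widetilde\CS$, we may replace $r$ by its rank.
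\item[(2)] Let $\beta'$ be obtained from $\beta$ by replacing each $\infty$ by $a$. The image of $\CV(\beta)$ in $\CV(\beta')$ has dimension at least $rk^nw\,\nu(a-m)^{s-|J|}\prod_{i\in J}\nu(\beta_i)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $W_J\subset\widetilde X$ be defined by $\sum_{i\in J}I_i$. Consider $\bQ$-divisors $R$ which tend to a class $R_\infty$ as the approximations improve. Assume that $R_\infty+t'\sum_{i\in J}L_i$ is nef for some $t'$. We claim that in the limit
\begin{equation}\label{morse}
k^{-n}h^0(W_J,kR)\to\frac1{d!}R_\infty^d\prod_{i\in J}(uL_i)^m,\qquad k^{-n}h^j(W_J,kR)\to0\quad(j>0).
\end{equation}
Specialize the equations of $W_J$ to powers of fixed general sections, and filter by monomials. The graded pieces are line bundles on a fixed complete intersection. Divided by $k$, each is a difference of bounded nef classes, the second of which tends to a combination of the $L_i$ with $i\in J$. Since $L_i^{m+1}=0$, the algebraic Morse inequalities give the second limit. (They apply uniformly after rounding the exponents, divided by $k$, to a fine finite grid.) The first limit follows from Riemann--Roch.

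Using \eqref{sandwich} for one $i\in J$, we reduce both assertions to line bundles. The ring $\CO/\sum I_i^{\beta_i}$ is filtered by $\prod_{i\in J}\nu(\beta_i)$ twists of $\CO_{W_J}$, indexed by monomials in the equations. So (1) follows from \eqref{morse}.

For (2), take a monomial of degree less than $\beta_i$ in the equations of $I_i$ for $i\in J$, and less than $a-m$ for $i\notin J$. The corresponding graded piece is a line bundle on $W_{\{1,\dots,s\}}$ with asymptotically $k^nw$ sections. By \eqref{morse} and the Koszul complex, almost all of them extend to $W_J$; the coefficients of the $L_i$ with $i\notin J$ stay non-negative in this complex. By \eqref{morse} again, almost all of these extend through the successive thickenings of $W_J$. Distinct monomials give independent elements of $\CV(\beta')$.
\end{proof}

Suppose that we have sections on the subschemes of $\widetilde X$ defined by $I_1^b,\dots,I_s^b$ which agree pairwise. The equations form a general regular sequence, and the derived direct image of $\CO_{\widetilde X}$ is $\CO_X$. So the sections glue on the union and descend to $X$. They give a section as in Lemma \ref{lift}, with
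\begin{equation}\label{twist}
B=(C_0+\lambda)(K+\delta H)+\delta'H .
\end{equation}

\begin{proof}[{\bf Proof of Theorem \ref{cube}.}]
The group $\Gamma$ preserves a lattice in $N^1(X)$, so its weights embed it discretely in a real vector space. Counted with multiplicities they have sum $0$. Hence at each non-zero point of $\Gamma\otimes\bR$ some weight of $N^1(X)$ is positive. There are two cases.

\medskip\noindent
{\bf Case 1.} {\it At some non-zero $x\in\Gamma\otimes\bR$, all the weights of $V$ are $\le0$.}

Take $s=2$, which is possible by \eqref{pair}. Take $\CS=\Sym^k\Omega_X$, $u=1$ and $\delta'=0$. Given $\eta>0$, choose $\lambda\gg C_0$. Then choose $T,E$ by Lemma \ref{lift} for the classes \eqref{twist}, then $a\gg T$, and put $b=a+T$. These choices do not depend on $\delta$.

By Lemma \ref{count}, the images of $\CV(b,\infty)$ and $\CV(\infty,b)$ in $\CV(b,b)$ both have dimension at least $1-\eta$ times the upper bound given in (1) for $\CV(b,b)$. Their intersection has dimension at least $1-2\eta$ times this bound. By Lemma \ref{lift}, its elements come from sections of $\CS(k(B+aA+E))$ on $X$. By the last sentence of Lemma \ref{count}(1), all such sections together generate a subsheaf of rank at least $(1-3\eta)r$.

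Apply Lemma \ref{rank}, and let $A_i\to L_i$ and $\delta\to0$. We find that $\Omega_X$ is dominated by a class $\Theta_1=c_1K+c_2(E+F)$, with $c_1,c_2>0$. Taking determinants gives $K+n\Theta_1\ge0$.

Let $D$ be in the relative interior of $\CC$. For large $c_3$, the class $\Theta=K+c_3(E+D)$ satisfies $\Theta\ge E+D$. A multiple of $\Theta$ dominates $\Omega_X$ and $T_X$. Condition (a) of Definition \ref{small} holds since $g^*D\lesssim D$; here we enlarge $E$ so that it is invariant. For (b), take $g_k\in\Gamma$ at bounded distance from $kx$. This settles Case 1.

\medskip\noindent
{\bf Case 2.} {\it The origin is in the interior of the convex hull of the weights of $V$.}

{\it Step 1. Intersection numbers.} For generic $L$ and large $t$, we have $P^jL^m=(P+tL)^jL^m$. By Lemma \ref{mmp}(1), the values of this form on ample classes are non-negative and increase with the ample class $\delta H$. So the limits
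$$\Pi_j(L):=\lim_{\delta\to0}P^jL^m$$
exist. They are polynomial functions of degree $m$ of $L\in\Lambda$. They are $G$-equivariant, since $g^*H\lesssim H$. Let $\rho$ be the largest index such that $\Pi_\rho$ is not identically zero. For $j\le\rho$, the function $\Pi_j$ is not identically zero, as $P\lesssim H$. By minimality it vanishes nowhere on $\Lambda$.

Lemma \ref{limit}(3) gives $L_1,L_2,L_3\in\Lambda$ of distinct non-zero weights. By Lemma \ref{indep}, $L_1^mL_2^m$ and $L_1^mL_3^m$ are non-zero. Now repeat the proof of that lemma for monomials in $P,L_2,L_3$ multiplied by $L_1^m$, in the limit $\delta\to0$. The Hodge index theorem persists in the limit, and $P$ behaves as a class of weight $0$. We obtain
\begin{equation}\label{triple}
\Pi_j(L_1)\,L_2^mL_3^m\ne0\qquad(0\le j\le\rho).
\end{equation}
This is a Zariski open condition. From now on $(L_1,L_2,L_3)$ is a {\it generic} triple which satisfies it. In particular $\rho\le c$.

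\smallskip
{\it Step 2. Gluing.} Assume that $\CS=\CO_X$ or that $\rho=0$. Take $\lambda=1$, and take $T,E$ from Lemma \ref{lift} for the classes \eqref{twist} with $\delta,\delta'\le1$. Fix a rational $\varepsilon>0$. Put $u=\varepsilon/a$ and $b=\lceil a(1+T/\varepsilon)\rceil$.

Expand the bound of Lemma \ref{count}(1), and let $\delta\to0$. By \eqref{triple}, the term containing $L_1^mL_2^mL_3^m$ has exact order $\delta'^{\,c-\rho}$. The others are $O(\delta'^{\,c-\rho+1})$, by the definition of $\rho$. By our assumption, the summand $2C_0P$ contributes nothing.

Given $\eta>0$, choose $a$ large, then $\delta'>0$ small, then $\delta$ small. Every restriction map between the spaces $\CV(\beta)$ which replaces some entries $\infty$ by $a$ now has kernel and cokernel of relative dimension at most $\eta$. The ratio $b/a$ is bounded in terms of $\varepsilon$. So, if $\eta$ is small enough, we may treat all these maps as bijections in the next paragraph. The cost is to replace $\CV(a,a,a)$ by a subspace of arbitrarily small relative codimension.

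Start with $\sigma\in\CV(a,a,a)$. Extend it to $\sigma_1\in\CV(a,\infty,\infty)$, $\sigma_2\in\CV(\infty,a,\infty)$ and $\sigma_3\in\CV(\infty,\infty,a)$. The sections $\sigma_2$ and $\sigma_3$ agree in $\CV(\infty,a,a)$. Extend their common image in $\CV(b,a,a)$ to $\tau_1\in\CV(b,\infty,\infty)$. Define $\tau_2$ and $\tau_3$ in the same way. Then $\tau_1$ and $\sigma_3$ agree in $\CV(b,a,a)$, hence in $\CV(b,\infty,a)$. Likewise $\tau_2$ and $\sigma_3$ agree in $\CV(\infty,b,a)$. So $\tau_1$ and $\tau_2$ agree in $\CV(b,b,a)$, hence in $\CV(b,b,\infty)$. By symmetry the $\tau_i$ agree pairwise.

By Lemma \ref{lift}, a subspace of $\CV(a,a,a)$ of arbitrarily small relative codimension comes from sections of $\CS(k(B+\varepsilon A+E))$ on $X$.

\smallskip
{\it Step 3. We have $\rho=0$.} Apply Step 2 to $\CS=\CO_X$, with $\delta,\delta'\le\varepsilon$. Letting $\varepsilon\to0$ shows that $K+E$ is pseudo-effective. The class $P_\sigma(K+E)$ is movable and periodic, so it is zero.

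Suppose $\rho\ge1$, so that $c\ge1$. Let $\theta=1/(4n)$. Let $D$ be a general divisor on $\widetilde X$ such that $D/k$ is ample and close to $\theta(P+t'L_1)$, with $t'$ large. The proof of Lemma \ref{count}(2), with $\lambda=1-\theta$, shows that the elements of $\CV(a,a,a)$ divisible by the equation of $D$ form a subspace of relative dimension more than $1/2$. So a non-zero one comes from a section on $X$.

Write the divisor of this section as $D_0+D_1$, where $D_0$ is the part supported on $N_\sigma(K+E)$. The coefficients of $N_\sigma$ are lower semicontinuous, and $K+E\equiv N_\sigma(K+E)$. So the class of $D_1/k$ tends to $0$ with $\varepsilon$. Put $W=W_{\{1,2,3\}}$. The initial form along $W$ of the equation of $D_1$ vanishes on $D\cap W$. Therefore
$$D\cdot W\cdot H^{c-1}\le D_1\cdot W\cdot H^{c-1}.$$
In the limit we get $\Pi_1(L_1)L_2^mL_3^mH^{c-1}=0$, contrary to \eqref{triple}.

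\smallskip
{\it Step 4. Conclusion.} Step 2 now applies to $\CS=\Sym^k\Omega_X$. As in Case 1, Lemmas \ref{count}(1) and \ref{rank} show that $K+(n+1)(B+\varepsilon A+E)$ dominates $\Omega_X$. Let $\varepsilon,\delta,\delta'$ tend to $0$. Then $\Omega_X$ is dominated by $c_1K+c_2E$, with $c_1,c_2>0$. As before, a multiple of a periodic pseudo-effective class $K+c_3E$ dominates $\Omega_X$ and $T_X$. With $E$ invariant, this class is small.
\end{proof}

\section{Manifolds with small tangent bundle}\label{s5}

A {\it cover} of $(X,G)$ is a projective manifold $X'$ with a generically finite surjective morphism to $X$, together with a group of automorphisms lifting a finite-index subgroup of $G$. Covers, and positive-dimensional bases of invariant fibrations, inherit the property of being non-elementary. Indeed, pull back a non-zero movable class to the graph, take $P_\sigma$ and push forward to $X$. The result is again movable and non-zero \cite[Chapters III and V]{Ny}.

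\begin{theorem}\label{flat}
Let $G\le\Aut(X)$ be finitely generated and non-elementary. Assume that all covers of $(X,G)$ are primitive and that a small class $\Theta$ dominates $\Omega_X$ and $T_X$. Then some cover has a non-zero holomorphic $1$-form.
\end{theorem}

Throughout this section we assume that all covers have irregularity $0$, and we seek a contradiction.

We enlarge $\Theta$ freely by the following rule, which is immediate from Definition \ref{small}. Let $\Delta$ be an invariant effective divisor. Let $M$ be a class which is invariant modulo the components of $\Delta$, with $M+C(\Theta+\Delta)\ge0$. Then $M+(C+1)(\Theta+\Delta)$ is small. In particular the hypotheses pass to covers, since ramification divisors are invariant.

\subsection*{Bounded functions}
A rational function $f$ on a $G$-variety is {\it bounded} if the polar divisors of the $g^*f$, $g\in G$, have bounded degree. Bounded functions form an invariant subfield which is algebraically closed in the function field. On $X$ and its covers they are constant, since otherwise the polar divisor would give a periodic movable class.

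\begin{lemma}\label{closed}
Let $G$ act on a projective manifold of irregularity $0$ whose bounded functions are constant. Every invariant dense Zariski open subset $U$ satisfies $\CO(U)=\bC$ and $H^1(U,\bC)=0$. There is no non-zero invariant finite-dimensional space of closed rational $1$-forms.
\end{lemma}

\begin{proof}
Regular functions on $U$ are bounded, hence constant. Since the irregularity is $0$, the group $H^1(U,\bC)$ is spanned by logarithmic differentials of units, so it is zero. A space of forms as in the statement is regular on some such $U$. Its members are exact there, hence zero.
\end{proof}

The next lemma and its use are in the spirit of the jet arguments of Pillay and Ziegler \cite{PZ}.

\begin{lemma}\label{free}
Let $M$ and $Q$ be $G$-varieties, and $\CE$ an equivariant vector bundle over the generic point of $M$. Assume that bounded functions on $Q$ are constant. Then every equivariant rational map $\Phi:M\times Q\dashrightarrow\bP(\CE)$ over $M$ is independent of the second variable.
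\end{lemma}

\begin{proof}
For very general $x\in M$, let $f$ be a ratio of linear forms composed with $\Phi(x,\cdot)$. Then $g^*f$ is a ratio of linear forms composed with $\Phi(g^{-1}x,\cdot)$. So $f$ is bounded.
\end{proof}

The lemma also applies to maps into $\CE$, its Grassmannians and its symmetric products.

\subsection*{The structure group}
We use a version of Zimmer's algebraic hull. A {\it reduction} is a principal subbundle $R$ of the frame bundle, over a dense open set, with a connected algebraic structure group $\sH\subset\GL_n$. We require that each $g\in G$ maps $R$ to $R\nu$ for some $\nu$ in the normalizer of $\sH$. The maps $p\mapsto g(p)\nu^{-1}$ form a group $\widehat G$ acting on $R$, which is an extension of $G$ by $\sH$. It acts biregularly on the closure of $R$ in the projective completion of $T_X^{\oplus n}$.

Replace $X$ by a cover on which $\dim\sH$ is minimal. The reduction is defined over an invariant open set $U$. We may assume that $\Delta=X\setminus U$ is a normal crossing divisor.

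\begin{lemma}\label{hull}
Functions on $R$ which are bounded for $\widehat G$ are constant.
\end{lemma}

\begin{proof}
They define a $\widehat G$-invariant fibration $R\dashrightarrow W$. The $\sH$-invariant ones are bounded functions on $X$. So, by Rosenlicht's theorem, we may take $W=\sH_1\backslash\sH$. Each element of $\widehat G$ can be composed with an element of $\sH$ so as to fix the origin of $W$. It then preserves the fibre $R_1$ over the origin, which is a principal $\sH_1$-bundle. Thus $R_1$ is a reduction with group $\sH_1^0$ over the cover $R_1/\sH_1^0$. By minimality $\sH_1=\sH$.
\end{proof}

\begin{proposition}\label{parallel}
The group $\sH$ is not trivial.
\end{proposition}

\begin{proof}
Otherwise $U$ has a coframe $\theta$ on which $G$ acts by constant matrices. By Lemma \ref{closed}, its structure functions are constant, and the Lie algebra $\mathfrak g$ which they define is perfect. Consider the equivariant flat connection $\nabla=d+\operatorname{ad}\theta$ on $\CO_U\otimes\mathfrak g$.

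We first show that $\nabla$ has regular singularities. Reduce modulo a large prime $p$. The $p$-curvature along a vector field of $\mathfrak g$ has poles of order $O(p)$ along $\Delta$. The coefficients of its characteristic polynomial are horizontal. So they are $p$-th powers of sections of $C\Delta$, with $C$ independent of $p$. By Lemma \ref{closed} and semicontinuity they are constant. The spectral variety of the $p$-curvature is thus a union of graphs of forms with constant coefficients in $\theta$.

By Bitoun's theorem \cite{Bi}, this variety is Lagrangian for large $p$. So the forms are closed, and they vanish because $\mathfrak g$ is perfect. The $p$-curvatures are therefore nilpotent for almost all $p$. By Katz's theorem \cite[Theorem 13.0]{Kat}, the singularities are regular.

After a finite \'etale cover of $U$, the monodromy group has connected Zariski closure. If it is trivial, there is an algebraic horizontal frame on $U$. This frame is constant, so $\operatorname{ad}\theta=0$, which is absurd. The group is not solvable either, because $H^1(U,\bC)=0$.

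We thus get a Zariski dense representation of $\pi_1(U)$ in the adjoint semisimple quotient, with $G$-invariant kernel. Its Shafarevich map \cite{Ko} is invariant and non-constant, hence birational. In other words the representation is big. A smooth quasi-projective variety with a big Zariski dense representation in a semisimple group is of log general type \cite{CDY}. So the invariant class $K_X+\Delta$ is big, a contradiction.
\end{proof}

We now extract from $R$ a torsor $Q\to Y$ under a commutative group $\bG$ of dimension $e\ge1$.
\begin{itemize}
\item[(a)] If $\sH$ is not unipotent, let $\mathsf B$ be a Borel subgroup and $Y=R/\mathsf B$. Choose a non-trivial character $\chi$ of $\mathsf B$, with associated line bundle $\CL$. If $\sH$ is not solvable, choose it so that $\CL=\det T_{Y/X}$. Put $Q=R/\ker\chi$ and $\bG=\bG_m$.
\item[(b)] If $\sH$ is unipotent, put $Y=X$, $Q=R/[\sH,\sH]$ and $\bG=\sH/[\sH,\sH]=\bG_a^e$.
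\end{itemize}
Lift generators of $G$ to elements of $\widehat G$, normalizing $\mathsf B$ in case (a). From now on $G$ denotes a finite-index subgroup of the group generated by these lifts which fixes all characters of $\mathsf B$ and $\sH$. It acts on $Q$ and normalizes $\bG$. The variety $Q$ has irregularity $0$. By Lemma \ref{hull}, its bounded functions are constant.

\subsection*{Invariant fibrations of $Q$ and $Q\times Q$}
A fibration is {\it vertical} if its fibres are contained in fibres of the projection to $X$, respectively to $X\times X$.

\begin{lemma}\label{fibQ}
Every non-constant invariant fibration $Q\dashrightarrow W$ is vertical.
\end{lemma}

\begin{proof}
Otherwise $\bC(W)\cap\bC(X)=\bC$, by primitivity. Take smooth equivariant models on which both maps are morphisms. An ample class on $W$ has an unbounded orbit. A limit of normalized translates gives a non-zero nef class $L$ on $Q$ which is trivial on the fibres over $W$. It is also trivial on the general fibres over $X$, since $G$ maps these to one another with bounded degree. So the nef reduction of $L$ is constant, a contradiction.
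\end{proof}

\begin{lemma}\label{fibQQ}
A fibration $\pi:Q\times Q\dashrightarrow W$ which is invariant under the diagonal action is vertical, or factors through one of the two projections.
\end{lemma}

\begin{proof}
Let $\CG_{(x,y)}\subset T_xQ\oplus T_yQ$ be the tangent space to the fibre. By Lemma \ref{free}, its projection to $T_xQ$ and its intersection with $T_xQ$ do not depend on $y$. They define invariant fibrations of $Q$. The same holds for the second factor. If neither projection is surjective, Lemma \ref{fibQ} shows that $\pi$ is vertical.

Assume that the second projection is surjective. Divide each factor by the fibration given by its intersection with $\CG$. Then $\pi$ is defined on a product $Q_1\times Q_2$. There $\CG$ is the graph of an isomorphism $\phi(x,y)$ from a subspace $\mathcal H_x\subset T_xQ_1$ onto $T_yQ_2$. We must show that $Q_2$ is a point.

By Lemma \ref{free}, $\phi(x',y)^{-1}\phi(x,y)$ does not depend on $y$. So the vector fields $y\mapsto\phi(x,y)\xi$, with $\xi\in\mathcal H_x$, form a $G$-invariant space $\mathfrak v$ independent of $x$. A basis of $\mathfrak v$ is a rational frame on $Q_2$.

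For general $(z,y)\in W\times Q_2$ there are finitely many $x$ with $\pi(x,y)=z$. So $d\pi$ defines a finite set of linear maps $\mathfrak v\to T_zW$. By Lemma \ref{free}, this set does not depend on $y$. Hence every $v\in\mathfrak v$ descends to $W$, and $[v,\CG]\subset\CG$.

A local section $\xi$ of $\mathcal H$ gives a section $\xi+v'(x)$ of $\CG$, with $v'(x)\in\mathfrak v$. Its bracket with $v$ is $[v,v'(x)]$. This lies in $\CG$ and is tangent to $Q_2$, so it is zero. Thus $\mathfrak v$ is commutative and the dual forms are closed. By Lemma \ref{closed}, $Q_2$ is a point.
\end{proof}

\subsection*{Polarizations}
Every bundle $\CE$ associated with $R$ is dominated by a small class. Indeed, a representation of $\sH$ is a quotient of a subrepresentation of a sum of tensor spaces. So we may assume that $\CE$ is a subbundle of a sum of tensor bundles. Then $\CE^\vee$ is dominated by a multiple of $\Theta$. The class $c_1(\CE^\vee)$ is invariant modulo $\Delta$, so we can enlarge $\Theta$ to make $c_1(\CE^\vee)\le\Theta$. Now use $\CE=\bigwedge^{\rk\CE-1}\CE^\vee\otimes\det\CE$.

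Take a smooth projective equivariant model of $Y$, of dimension $d$. Over $U$, the bundle $T_{Y/X}$ is a quotient of the pull-back of the adjoint bundle of $R$. So, if $Y\ne X$, the line bundle $\CL$ is a quotient of an exterior power of that pull-back, and it is ample on the fibres.

Let $\Theta_Y$ be a large multiple of the sum of $\Theta$ and the boundary of $Y$, plus $\CL$ in case (a). It is small. It dominates the pull-back of $T_X$, the sheaf $T_{Y/X}$ and, in case (a), $\CL^{\pm1}$. Fix an ample class $H_Y$. For $\delta\to0$, choose $\bQ$-divisors $D=D_\delta$ with $D-\Theta_Y$ ample and between $\delta H_Y$ and $2\delta H_Y$. They are quasi-invariant, and
$$v:=\vol(D)\longrightarrow0 .$$
If $Y\ne X$, there is a nef class $\le D$ whose restriction to the general fibre over $X$ is $\CL$. By Lemma \ref{fibQ}, invariant fibrations of $Y$ are vertical. So case (2) of Corollary \ref{round} would give $v\gtrsim1$. Therefore, along a subsequence,
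\begin{equation}\label{width}
\epsilon_1(D)\lesssim v^{1/d}.
\end{equation}

The quotient $(Q\times Q)/\bG$ by the diagonal action is birational to a projective bundle $Z=\bP(\CW)$ over $Y\times Y$. In case (a), we take $\CW=\CO\oplus(\CL\boxtimes\CL^{-1})$. In case (b), replace $\Delta$ by a multiple so that the class of $Q$ comes from $H^1(X,\CO(\Delta))^{\oplus e}$. The difference of its two pull-backs defines an extension
$$0\to\CO\to\CW\to\bigl(\CO(-\Delta)\boxtimes\CO(-\Delta)\bigr)^{\oplus e}\to0 .$$
In both cases $\bG$ acts on $\CW$. The diagonal of $Q$ gives a section $\Sigma\subset Z$ over the diagonal of $Y$, on which $\CO_Z(1)$ is trivial. We may assume that $\Theta_Y\boxtimes\Theta_Y$ dominates $\CW$. In case (b), this follows from the argument above applied to $\sH\times\sH$, for which all determinants are trivial.

The classes $D_Z=\CO_Z(1)+2(D\boxtimes D)$ are quasi-invariant, since $G$ acts on $\CW$ outside the boundary. There is a nef class $\le\CO_Z(1)+D\boxtimes D$ which restricts to $\CO(1)$ on the general fibre. Hence $\vol(D_Z)\gtrsim v^2$.

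Apply Corollary \ref{round} to $D_Z$, and let $\epsilon$ be the Seshadri constant of the ample approximation. In case (1) we have $\epsilon\gtrsim v^{2/(2d+e)}$. In case (2) we use Lemma \ref{fibQQ}, and test the fibres on sums of the nef classes just found and of Fujita approximations of $D$. A vertical fibre has degree $\gtrsim1$. Any other fibre contains a copy of $Q$ and is vertical in the other factor; it has dimension at least $d+e$ and degree $\gtrsim v$. In all cases $\epsilon/v^{1/d}\to\infty$. So we can choose integers $\lambda=\lambda_\delta\ge1$ with
\begin{equation}\label{scale}
\lambda\epsilon>\dim Z\qquad\text{and}\qquad\lambda v^{1/d}\to0 .
\end{equation}

\begin{proof}[{\bf End of the proof of Theorem \ref{flat}.}]
Fix a small $\delta$. The implied constants below depend neither on $\delta$ nor on $p$. We spread out the following data.
\begin{itemize}
\item[(i)] Sections of some $k\lambda D_Z$ which separate $(k\dim Z)$-jets at a general point.
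\item[(ii)] A point $y\in Y$ and a covering family of curves $C$ through it with $D\cdot C<2\epsilon_1(D)\mult_yC$. It exists by \cite{BDPP}, applied to the blow-up of a very general point.
\item[(iii)] An ample $A\le D$ on a higher model with $D\cdot A^{d-1}\le2A^d$. It exists by the orthogonality estimate of \cite{BDPP}.
\item[(iv)] Sections expressing that $T_{Y/X}$ and the pull-back of $T_X$, twisted by $D$, have generically generated symmetric powers.
\end{itemize}
Reduce modulo a large prime $p$. Let $\mathrm{Fr}$ denote the Frobenius morphism.

Products of $\lceil p/k\rceil$ of the sections (i) separate $(p\dim Z)$-jets. So they span the function field of $Z$ over its subfield of $p$-th powers. They are sections of $\Sym^j\CW\otimes(M\boxtimes M)$, where $j\lesssim p\lambda$ and $M=2jD$. View such sections as polynomials in the fibre coordinates $z$.

In case (a), keep only the monomials whose exponent is divisible by $p$. In case (b), apply $\partial_{z_1}^{p-1}\cdots\partial_{z_e}^{p-1}$. These operators are globally defined and linear over $p$-th powers. They map onto the rational functions of $z^p$ with coefficients in the function field of $Y\times Y$.

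Put $l=\lfloor j/p\rfloor$ and $\CF=\mathrm{Fr}_*\CO_Y(M)$. We obtain sections of $\mathrm{Fr}^*(\Sym^l\CW)\otimes(M\boxtimes M)$, that is, of $\Sym^l\CW\otimes(\CF\boxtimes\CF)$. They generate at the generic point of $Z$ the bundle $\CO_Z(l)\otimes(\CF\boxtimes\CF)$, which has rank $p^{2d}$.

The restriction of this bundle to $\Sigma$ is $\CF\otimes\CF$. We have $h^0(\CF\otimes\CF)=h^0(\mathrm{Fr}^*\CF\otimes\CO(M))$. The last bundle has rank $p^d$. It has a filtration whose graded pieces embed in $\Omega_Y^{\otimes i}(2M)$, with $i<dp$ \cite{Su}. By (iv), $T_Y$ twisted by a fixed multiple of $D$ is nef on general complete intersection curves of $A$. So, by (iii), these pieces have maximal slope $\lesssim p\lambda A^d$. By \eqref{langer} and \eqref{scale},
$$h^0(\CF\otimes\CF)\lesssim p^{2d}\lambda^dv,\qquad\text{hence}\qquad h^0(\CF\otimes\CF)\le p^{2d}/2 .$$
Therefore the determinant of any $p^{2d}$ sections of $\CO_Z(l)\otimes(\CF\boxtimes\CF)$ vanishes to order at least $p^{2d}/2$ along $\Sigma$.

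These determinants span a non-zero $\bG$-module. An eigenvector in it is a monomial in $z$ in case (a), and does not involve $z$ in case (b). Its coefficient is a non-zero section of
$$\det(\CF\boxtimes\CF)\otimes(\CL\boxtimes\CL^{-1})^{i},\qquad0\le i\le lp^{2d},$$
where the last factor is absent in case (b). This section vanishes to order at least $p^{2d}/2$ along the diagonal.

Restrict it to a general slice $Y\times\{y'\}$, and specialize $y'$ to $y$. By Riemann--Roch, $c_1(\CF)\equiv p^{d-1}\bigl(M+\frac{p-1}2K_Y\bigr)$. Also $K_Y\cdot C$ and $\CL\cdot C$ are $\lesssim D\cdot C$. So we get an effective divisor with multiplicity at least $p^{2d}/2$ at $y$, and with degree $\lesssim p^{2d}\lambda\,D\cdot C$ on the curves (ii). It follows that $\lambda\epsilon_1(D)\gtrsim1$. For small $\delta$ this contradicts \eqref{width} and \eqref{scale}.
\end{proof}

\section{Proofs of Theorem \ref{main} and Corollary \ref{cor}}\label{s6}

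\begin{lemma}\label{dense}
Suppose that a non-elementary group $G\le\Aut(X)$ preserves a fibration $X\dashrightarrow W$ with $0<\dim W<n$. Then there is a non-zero nef class on $X$ all of whose translates vanish on the general curves of the general fibres.
\end{lemma}

\begin{proof}
The action on $W$ is non-elementary. Lemma \ref{limit}(2) does not use primitivity, so some $g\in G$ has positive entropy on $W$. It has a nef eigenclass with eigenvalue greater than $1$. Pull this class back to the graph. It descends to $X$, because the divisors which are exceptional over $X$ are periodic.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}.}]
Assume that $G$ contains $\Gamma\cong\bZ^{\oplus2}$ with all non-trivial elements of positive entropy. Choose a finitely generated subgroup $G_0\supset\Gamma$ with the same Zariski closure as $G$ in $\GL(N^1(X))$. It is non-elementary.

It is also primitive. Otherwise apply Lemma \ref{dense} to a finite-index subgroup. By density, the vanishing holds for the translates under a finite-index subgroup of $G$. Take a sum of translates which form a basis of the span of all of them. Its nef reduction contradicts the primitivity of $G$.

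Among all invariant fibrations $X'\dashrightarrow X_0$ of all covers of $(X,G_0)$, choose one with $\dim X_0>0$ minimal; we allow $X_0=X'$. The action on $X_0$ is non-elementary. All its covers are primitive, by minimality.

We may assume that $X'\to X$ is generically Galois with group $\Phi$, and that the group acting on $X'$ centralizes $\Phi$. The conjugates of our fibration define a map $X'\dashrightarrow X_0^{|\Phi|}$. It is equivariant for the diagonal action, and it is generically finite because $X$ is primitive. So an element has positive entropy on $X$ exactly when it does on $X_0$. A finite extension of $\Gamma$ contains $\bZ^{\oplus2}$ with finite index. Hence Theorems \ref{cube} and \ref{flat} apply to $X_0$. Thus some cover of $X_0$, and then some cover of $(X,G_0)$, has a non-zero holomorphic $1$-form.

The branch divisors of the latter cover are $G_0$-periodic, so their classes are $G$-periodic. As $G$ is non-elementary, each of these divisors equals $N_\sigma$ of its class, so it is itself $G$-periodic. The complement of their orbits has only finitely many \'etale covers of a given degree. Take the compositum of the conjugates of our cover. We obtain a generically Galois cover $X'\to X$, with group again denoted by $\Phi$, which has positive irregularity and to which all of $G$ lifts.

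The fibration defined by the Albanese map of $X'$ is $\Phi$-invariant, so it descends to $X$. By primitivity, the Albanese map is generically finite onto its image. In particular $\kappa(X')\ge0$. Ratios of pluricanonical forms are bounded functions, so $\kappa(X')=0$. By Kawamata's theorem \cite{Kaw}, the Albanese map is birational. Thus $X$ is birational to $\operatorname{Alb}(X')/\Phi$, and the elements of $G$ lift to affine automorphisms.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cor}.}]
Since $G$ has an element of positive entropy, $\dim N^1(X)\ge2$. So $N^1(X)$ has no periodic ray. Hence $G$ is non-elementary and $X$ has no periodic divisor. The group is primitive by Lemma \ref{dense}.

By Theorem \ref{main}, the normalization $X'$ of $X$ in the function field of an abelian variety is an equivariant finite cover. Its branch divisor is periodic, hence empty. So $X'\to X$ is \'etale, by purity. The birational morphism $X'\to\operatorname{Alb}(X')$ has no exceptional divisor for the same reason. It is therefore an isomorphism.
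\end{proof}

\end{document}
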